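\documentclass{amsart}

\usepackage{amssymb,amsfonts,esint}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Hausdorff dimension of Ricci limit spaces]{The possible Hausdorff dimensions of\\ Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set of an $\RCD(K,N)$ space of rectifiable dimension $k$ has Hausdorff dimension at most $\frac12\big(k-1+\sqrt{(k-1)(N-1)}\big)$. Together with matching examples, this determines every pair of rectifiable and Hausdorff dimensions that occurs for a Ricci limit of $n$-manifolds. In particular, the two dimensions always agree when $n\le 9$, and a non-integer Hausdorff dimension occurs for each $n\ge 10$.
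\end{abstract}

\maketitle

A Ricci limit space is a pointed Gromov-Hausdorff limit $X$ of complete Riemannian $n$-manifolds with a common lower Ricci curvature bound. Let $\mathcal R^k$ be the set of points of $X$ all of whose tangent cones are $\R^k$. Exactly one of these sets has full limit measure \cite{ChCo97,CoNa12}, and its index $k$ is the rectifiable dimension of $X$. We call $\mathcal S=X\setminus\mathcal R^k$ the singular set. The same notions make sense on $\RCD(K,N)$ spaces with $N<\infty$ \cite{MN19,BS20}; these include Ricci limit spaces, with $N=n$.

Cheeger and Colding showed that $\dim_H X\le n-1$ when the manifolds collapse \cite{ChCo97}, and asked whether the singular set can have larger Hausdorff dimension than the regular set \cite[Page 15]{ChCo00}. Pan and Wei \cite{PW22} showed that it can: for each $\beta>0$ and all large $n$, they found a limit with $k=2$ and $\dim_H\mathcal S=1+\beta$. Their spaces are Grushin halfplanes \cite{DHPW23}. This leaves the problem of deciding, for given $n$ and $k$, which Hausdorff dimensions are possible. We solve this problem here. For $1\le k\le N$, put
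$$D(k,N)=\frac{k-1+\sqrt{(k-1)(N-1)}}{2}.$$

\begin{thmA}
Let $X$ be an $\RCD(K,N)$ space of rectifiable dimension $k\ge 1$. Then\\
(1) $\dim_H\mathcal S\le D(k,N)$;\\
(2) $k\le \dim_H X\le\max\{k,D(k,N)\}$.
\end{thmA}

\begin{thmB}
Let $k\ge2$ and $n\ge k+4$ be integers, and let $k-1<d\le D(k,n)$. Then $\R^n$ carries a complete metric with $\Ric>0$ whose asymptotic cone has rectifiable dimension $k$ and a singular set of Hausdorff dimension $d$.
\end{thmB}

The inequality $D(k,n)>k$ holds exactly when $k\ge2$ and $n>k+4+\frac4{k-1}$. The last expression has minimum $9$, attained at $k=3$. Since $\R^k$ is a limit of flat $n$-manifolds, the two theorems give a complete list.

\begin{corC}
Let $1\le k\le n$ be integers. There is a Ricci limit of $n$-manifolds with rectifiable dimension $k$ and Hausdorff dimension $d$ if and only if
$$k\le d\le\max\{k,D(k,n)\}.$$
In particular, $d=k$ whenever $n\le 9$ or $n\le k+4$, while non-integer values of $d$ occur for every $n\ge10$.
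\end{corC}

Theorem A(2) comes from a uniform estimate with no loss in the exponent. With $D=D(k,N)$ and $T\ge1$, set
$$\Theta_k(T)=T^{\max\{k,D\}}\ \text{ if } D\ne k,\qquad \Theta_k(T)=T^k(1+\log T)\ \text{ if } D=k.$$

\begin{thmD}
Let $X$ be an $\RCD(-1,N)$ space of rectifiable dimension $k\ge1$, and let $0<r\le R\le1$. Then an $r$-separated subset of a ball of radius $R$ has at most $C(N)\,\Theta_k(R/r)$ points.
\end{thmD}

Thus the Hausdorff measure of dimension $\max\{k,D\}$ is locally finite when $D\ne k$. The logarithm cannot be removed; see Remark \ref{rem_log}.

The closest earlier upper bound that we know is due to Navarro, Pan, and Zhu \cite[Theorem B]{NPZ26}. They consider $\RCD(0,N)$ spaces on which a simply connected nilpotent Lie group of dimension $k-1$ acts with a ray as quotient. They prove $N\ge4s(s-1)+k$ if a closed $\R$-subgroup has an orbit of Hausdorff dimension $s>1$. For $k=2$ this says $s\le D(2,N)$. Theorem A requires no symmetry. The metrics in Theorem B are a direct extension of those in \cite{Wei88,PW22}, with a line replaced by $\R^{k-1}$. The main point of this paper is that no other construction does better.

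Here is the idea. On a set of full measure, the reference measure is $\m=\theta\mathcal H^k$. In polar coordinates about a point, let $h$ be the density of $\m$ along a geodesic, so that $J=h/\theta$ is the density of $\mathcal H^k$. Han's improved Bochner inequality \cite{Han18} leads to a Riccati inequality that treats $J$ and $\theta$ separately. It implies that $J$ grows at most like $\tau^{k-1-D}$, where $\tau$ is the distance to the cut point. Almost Euclidean balls of radius $r$ carry $\mathcal H^k$-measure at least $cr^k$, so this bounds how many of them there are. The other balls are handled by induction on $k$.

To carry this out, we must identify $\Delta f-\tr\Hess f$ with $\langle\nabla\log\theta,\nabla f\rangle$. The relation between this difference and $\theta$ was studied in \cite{BGHZ23,BG26}, and Ren \cite{Ren26} recently proved the identity in a distributional form. We need it along individual geodesics, and we give a separate proof of that form (Proposition \ref{density_ray}).

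\section{The examples}

\subsection{Riemannian metric on $\R^n$}

Let $k,n,d$ be as in Theorem B. In this section we write $m=k-1$, $q=n-k$, and $d=m(1+a)$ with $a>0$. The condition $d\le D(k,n)$ is equivalent to $4ma(1+a)\le q$. On $[0,\infty)\times S^q\times\R^m$, consider
$$g=dr^2+f(r)^2ds_q^2+h(r)^2|dv|^2,\qquad f(r)=r(1+r^2)^{-1/4},\quad h(r)=(1+r^2)^{-a/2}.$$
This is a smooth complete metric on $\R^{q+1}\times\R^m=\R^n$. For unit vectors $U$ and $W$ tangent to $S^q$ and $\R^m$, respectively,
\begin{align*}
\Ric(\partial_r,\partial_r)&=-q\frac{f''}f-m\frac{h''}h=\frac{\left(\frac q4-ma(1+a)\right)r^2+\frac{3q}2+ma}{(1+r^2)^2},\\
\Ric(W,W)&=-\frac{h''}h-(m-1)\frac{(h')^2}{h^2}-q\frac{f'h'}{fh}=a\,\frac{\left(\frac q2-1-ma\right)r^2+q+1}{(1+r^2)^2},\\
\Ric(U,U)&=-\frac{f''}f+(q-1)\frac{1-(f')^2}{f^2}-m\frac{f'h'}{fh}\ge-\frac{f''}{f}=\frac{r^2+6}{4(1+r^2)^2}.
\end{align*}
The last line uses $0<f'\le1$ and $h'\le0$. Mixed terms vanish. Since $ma\le q/4$ and $1\le q/4$, we have $\Ric>0$.

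\subsection{The asymptotic cone}

\begin{proof}[Proof of Theorem B]
In the coordinates $r=\lambda t$, $v=\lambda^{1+a}x$,
$$\lambda^{-2}g=dt^2+\lambda^{-2}f(\lambda t)^2ds_q^2+(\lambda^{-2}+t^2)^{-a}|dx|^2.$$
The spheres have radius at most $\sqrt{t/\lambda}$, so they disappear as $\lambda\to\infty$. On $Y=[0,\infty)\times\R^m$, let $d_\lambda$ be the length metric of $dt^2+(\lambda^{-2}+t^2)^{-a}|dx|^2$, where $1\le\lambda\le\infty$. We have $t^2\le\lambda^{-2}+t^2\le(t+\lambda^{-1})^2$. Translating curves by $\lambda^{-1}$ in $t$ therefore gives $d_\lambda\le d_\infty\le d_\lambda+2/\lambda$. Hence the asymptotic cone is $(Y,d_\infty)$.

The metric $d_\infty$ is invariant under Euclidean motions in $x$, and the map $(t,x)\mapsto(\mu t,\mu^{1+a}x)$ multiplies it by $\mu$. It follows that
$$d_\infty\big((0,x),(0,x')\big)=c\,|x-x'|^{\frac1{1+a}}$$
for some $c>0$. So $\{t=0\}$ has Hausdorff dimension $m(1+a)=d$. Points with $t>0$ are $k$-regular. At a point with $t=0$, the tangent cone is $Y$ itself, which is homeomorphic to a closed halfspace and is not Euclidean. Thus $\mathcal S=\{t=0\}$ and the rectifiable dimension is $k$.
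\end{proof}

\section{The Hausdorff measure along geodesics}

\subsection{Background}

After rescaling, we may assume that $(X,d,\m)$ is an $\RCD(-1,N)$ space with full support and rectifiable dimension $k$. A point has rectifiable dimension $0$. Unless stated otherwise, the constants $c,C$ and those implicit in $\asymp$ depend only on $N$. Integrals over subsets of $X$ are taken with respect to $\m$.

On balls of bounded radius we freely use volume doubling, the $(1,1)$-Poincar\'e inequality \cite{Raj12}, and the estimate $\sup_{B_{r/2}}|\nabla v|^2\le C\fint_{B_r}|\nabla v|^2$ for harmonic functions \cite{Jia14}. We also use the Gaussian heat kernel bounds \cite{JLZ16} and the second order calculus of \cite{Gig18}. Harmonic functions agree locally with test functions. For a map $u$ to $\R^k$ we write $G=G_u=(\langle\nabla u^i,\nabla u^j\rangle)$ for its Gram matrix. Fix a distance that metrizes pointed Gromov-Hausdorff convergence, and let $e(x,r)=e_k(x,r)$ be the distance from $(r^{-1}X,x)$ to $(\R^k,0)$. We rely on the following known results.

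\smallskip
(F1) Pointed normalized $\RCD(-1,N)$ spaces form a compact class \cite{GMS15}, on which the rectifiable dimension is lower semicontinuous \cite{Kit19}. An $\RCD(0,N)$ space with $N\ge2$ that contains a line is a product $\R\times Z$ of metric measure spaces, with $Z$ an $\RCD(0,N-1)$ space \cite{Gig13}. If $k=1$, then $X$ is a line, a halfline, a segment, or a circle \cite{KL16}.

(F2) The tangent module has dimension $k$. The limit $\theta(x)=\lim_{r\to0}\m(B_r(x))/(\omega_kr^k)$ exists in $(0,\infty)$ almost everywhere, and $\nu:=\theta^{-1}\m$ is the restriction of $\mathcal H^k$ to a set of full $\m$-measure \cite{AHT18,BS20,GP22}.

(F3) Tangent cones from the same sequence of scales vary continuously along the interior of a minimal geodesic \cite{CoNa12,Deng25}. In particular, $\mathcal R^k$ is relatively closed in that interior.

(F4) Along a convergent sequence of spaces, harmonic functions on $B_R(x_i)$ with bounded energy that vanish at $x_i$ subconverge to a harmonic function. The convergence is uniform and $W^{1,2}$-strong on smaller balls \cite{AH18}.

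(F5) For each $\delta>0$ there is $\epsilon(N,\delta)>0$ with the following property \cite{BPS21}. If $r\le\epsilon$ and $e(x,r)\le\epsilon$, then there is a harmonic map $u:B_{4r}(x)\to\R^k$ with
$$\fint_{B_{4r}(x)}\big(|G-I|+r|\nabla G|+r^2|\Hess u|^2\big)\le\delta.$$
(By (F1), the normalized measure is automatically close to the Euclidean one.) Conversely, an $\RCD(0,N)$ space with a global harmonic map satisfying $G_u=I$ splits as $\R^k\times Z$, with $u$ the projection \cite{ABS19}.

(F6) If $k<N$, then every test function $f$ satisfies $\mathbf\Gamma_2(f)\ge(Q(f)-|\nabla f|^2)\m$, where
$$Q(f)=\frac{(\tr\Hess f)^2}k+\frac{(\Delta f-\tr\Hess f)^2}{N-k}.$$
This is Han's inequality \cite{Han18} combined with $|\Hess f|^2\ge(\tr\Hess f)^2/k$.

(F7) Let $p\in X$ and $d_p=d(p,\cdot)$. There are unit speed minimal geodesics $\gamma_\alpha:[0,\ell_\alpha)\to X$ from $p$, each of maximal length, with disjoint interiors, such that
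$$\m=\int(\gamma_\alpha)_\#(h_\alpha\,dt)\,d\mathfrak q(\alpha)$$
for some measure $\mathfrak q$. We call them the \emph{rays} from $p$, even when $\ell_\alpha<\infty$. The density $h_\alpha$ is positive and locally Lipschitz on $(0,\ell_\alpha)$, and $H=(\log h_\alpha)'$ satisfies $H'+H^2/(N-1)\le1$ as a distribution. On $X\setminus\{p\}$, the Laplacian of $d_p$ is a Radon measure with absolutely continuous part $H\m$ and nonpositive singular part \cite{CM20}.
\smallskip

We record three consequences of (F7). First,
\begin{equation}\label{H_bound}
-C\big(1+(\ell_\alpha-t)^{-1}\big)\le H(t)\le C(1+t^{-1}).
\end{equation}
Second, let $\Phi^p_t$ move points a distance $t$ toward $p$ along the rays. Then \eqref{H_bound} gives
\begin{equation}\label{mcp}
(\Phi^p_t)_\#\big(\m|_{\{2t\le d_p\le2\}}\big)\le C\m.
\end{equation}
Third, a locally $W^{1,2}$ function $f$ is locally $W^{1,2}$ on almost every ray, with derivative $\langle\nabla f,\nabla d_p\rangle$. For Lipschitz $f$, this follows from $|\nabla(d_p+\epsilon f)|=\mathrm{lip}(d_p+\epsilon f)\ge1+\epsilon(f\circ\gamma_\alpha)'$, used with both signs of $\epsilon$. The general case follows by approximation.

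\subsection{Harmonic charts and the density $\theta$}

\begin{lem}\label{rigid}
Let $(X_i,x_i)$ be $\RCD(-\epsilon_i,N)$ spaces of rectifiable dimension $k$, with $\epsilon_i\to0$. Let $u_i:B_{R_i}(x_i)\to\R^k$ be harmonic, with $u_i(x_i)=0$ and $R_i\to\infty$. Suppose that $\fint_{B_R(x_i)}|G_{u_i}-I|\to0$ for every $R\ge1$. Then $(X_i,x_i)\to(\R^k,0)$, and $u_i$ subconverges to a linear isometry.
\end{lem}

\begin{proof}
By (F4) and (F5), any limit is a product $\R^k\times Z$, and the limit map is the projection. By (F1) the limit has rectifiable dimension at most $k$, so $Z$ is a point.
\end{proof}

It follows that there is $\delta_0(N)\in(0,1/8]$ with the following property. If $r\le1$, $u$ is harmonic on $B_r(x)$, and $\fint_{B_s(x)}|G-I|\le\delta_0$ for all $s\le r$, then
\begin{equation}\label{bilip}
\tfrac12d(x,y)\le|u(y)-u(x)|\le\tfrac32d(x,y)\quad\text{for all }y\in B_{4\delta_0r}(x).
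\end{equation}
Indeed, a sequence of counterexamples with $\delta_0\to0$, rescaled so that $d(x,y)=1$, would contradict Lemma \ref{rigid}.

The next lemma is a simple form of the transformation theorem \cite{CJN21,HH22}.

\begin{lem}\label{slow}
There is $\epsilon_0(N)>0$ such that the following holds. Let $0<r\le\rho\le\epsilon_0$, and suppose that $e(x,s)\le\epsilon_0$ for all $s\in[r,\rho]$. Let $u:B_\rho(x)\to\R^k$ be harmonic with $\fint_{B_\rho(x)}|G-I|\le\epsilon_0$. Then for $s\in[r,\rho]$,
$$\fint_{B_s(x)}G\ge c\,(s/\rho)^{1/4}I,\qquad\m(B_s(x))\ge c\,(s/\rho)^{k+1/4}\,\m(B_\rho(x)).$$
\end{lem}

\begin{proof}
For small $\epsilon_0$, the ratio $\m(B_s(x))/\m(B_{s/2}(x))$ is close to $2^k$ by (F1). Iterating gives the second inequality.

For a harmonic function $v$, put $A(s)=\fint_{B_s(x)}|\nabla v|^2$. We claim that for small $\epsilon_0$ and $s\in[r,\rho]$,
$$A(s)\le2^{1/4}A(s/2)\quad\Longrightarrow\quad A(s/2)\le2^{1/4}A(s/4).$$
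Otherwise, (F4) produces a harmonic function on the unit ball of $\R^k$ with $A(1)\le2^{1/4}$, $A(1/2)=1$, and $A(1/4)\le2^{-1/4}$. In $\R^k$ we have $A(s)=\sum_{j\ge0}c_js^{2j}$ with $c_j\ge0$. So equality holds in the Cauchy-Schwarz inequality $A(1/2)^2\le A(1)A(1/4)$, and only one $c_j$ is nonzero. Then $4^j=2^{1/4}$, which is impossible.

Now take $v=\xi\cdot u$ with $|\xi|=1$. Both $A(\rho)$ and $A(\rho/2)$ are close to $1$, so the claim can be iterated from $s=\rho$. This proves the first inequality at dyadic scales, and doubling gives the rest.
\end{proof}

Let $r\le1$. We say that $x$ is \emph{$r$-good} for $u$ if $u$ is harmonic on $B_{3r}(x)$ and
$$\fint_{B_r(x)}|G-I|+\int_0^{2r}\Big(\fint_{B_s(x)}|\nabla G|\Big)ds\le\delta_1.$$
Summing the Poincar\'e inequality over dyadic scales then gives $\fint_{B_s(x)}|G-I|\le C\delta_1$ for all $s\le r$. We fix $\delta_1(N)$ with $C\delta_1\le\delta_0$, so that \eqref{bilip} holds at $r$-good points.

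Choose a smooth function $0\le\chi\le1$ on symmetric matrices, equal to $1$ within distance $1/4$ of $I$ and to $0$ beyond distance $1/2$. With $(G^{ij})=G^{-1}$, put
$$\phi=\chi(G),\qquad E_j=\phi\sum_iG^{ji}\nabla u^i.$$
Then $\langle E_j,\nabla u^i\rangle=\phi\,\delta_{ij}$. Since $u$ is harmonic, $|\dv E_j|\le C|\nabla G|$. Choose also a smooth function $\psi\ge0$ with integral $1$, compactly supported in the unit ball of $\R^k$ and positive on $\{|\xi|\le1/2\}$. Let $\psi_s(\xi)=s^{-k}\psi(\xi/s)$. For an $r$-good point $x$ and $s\le\delta_0r$, define
$$F_s(x)=\int_{B_{3s}(x)}\psi_s(u-u(x))\,\phi,\qquad b_{j,s}(x)=\frac1{F_s(x)}\int_{B_{3s}(x)}\psi_s(u-u(x))\dv E_j.$$

\begin{lem}\label{good}
(1) If $x$ is $r$-good and $\theta(x)$ exists, then $\theta(x)\asymp r^{-k}\m(B_r(x))$.\\
(2) We have $|b_{j,s}(x)|\le C\fint_{B_{2s}(x)}|\nabla G|$. Along a geodesic $\gamma$ consisting of $r$-good points, $\log F_s$ is locally Lipschitz, and
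$$(\log F_s\circ\gamma)'=\sum_j(u^j\circ\gamma)'\;b_{j,s}\circ\gamma.$$
(3) At almost every good point, $F_s\to\theta/\sqrt{\det G}$ and $b_{j,s}\to\dv E_j$ as $s\to0$.
\end{lem}

\begin{proof}
By \eqref{bilip}, the function $\psi_s(u-u(x))$ vanishes on $B_{4\delta_0r}(x)\setminus B_{2s}(x)$ and is at least $cs^{-k}$ on $B_{s/3}(x)$. Moreover, $\fint_{B_{s/3}(x)}\phi\ge1-4\delta_0\ge1/2$. Hence
\begin{equation}\label{F_comp}
F_s(x)\asymp s^{-k}\m(B_s(x)),
\end{equation}
and the bound on $b_{j,s}$ follows. The vanishing lets us keep the domain of integration fixed when $s$ or the good point $x$ varies slightly. It also lets us integrate by parts: for smooth $\Psi$ supported in $\{|\xi|<s\}$,
\begin{equation}\label{parts}
\int_{B_{3s}(x)}(\partial_j\Psi)(u-u(x))\,\phi=-\int_{B_{3s}(x)}\Psi(u-u(x))\dv E_j,
\end{equation}
because the integrand on the left is $\langle\nabla(\Psi(u-u(x))),E_j\rangle$. Taking $\Psi=\psi_s$ proves (2).

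Next, $\partial_s\psi_s=-s^{-1}\sum_j\partial_j(\xi^j\psi_s)$. So \eqref{parts} gives $|\partial_s\log F_s(x)|\le C\fint_{B_{2s}(x)}|\nabla G|$. Since $x$ is $r$-good, integration yields $F_s(x)\asymp F_{\delta_0r}(x)$. With \eqref{F_comp}, this proves (1).

For (3), let $x$ be a Lebesgue point of $G$ and of $\dv E_j$ at which $\theta$ exists. Then $\phi(x)=1$, and the limit of $b_{j,s}$ follows from \eqref{F_comp}. Apply Lemma \ref{rigid} to the blow-ups of $G(x)^{-1/2}(u-u(x))$ at $x$. Along a subsequence and in suitable coordinates, $(u-u(x))/s$ converges to $\xi\mapsto G(x)^{1/2}\xi$, while $s^{-k}\m$ converges to $\theta(x)\,d\xi$. Thus
$$F_s(x)\to\theta(x)\int\psi(G(x)^{1/2}\xi)\,d\xi=\theta(x)/\sqrt{\det G(x)}.\qedhere$$
\end{proof}

\subsection{The derivative of $\theta$ along rays}

\begin{lem}\label{drift}
There is a measurable vector field $V$ such that $\Delta f-\tr\Hess f=\langle V,\nabla f\rangle$ almost everywhere, for every test function $f$. For a harmonic map $u$,
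$$\sum_j(\dv E_j)\nabla u^j=V-\nabla\log\sqrt{\det G}\quad\text{a.e. on }\{|G-I|<1/4\}.$$
\end{lem}

\begin{proof}
Let $u^1,\dots,u^k$ be test functions. Since the tangent module has dimension $k$,
$$(\det G)\nabla f=\sum_{i,j}(\mathrm{adj}\,G)_{ij}\langle\nabla f,\nabla u^j\rangle\nabla u^i$$
almost everywhere; both sides vanish where $\det G=0$. All coefficients are bounded Sobolev functions. By the Leibniz rules, the operator $\dv-\tr\nabla$ commutes with multiplication by such functions. Applying it shows that on $\{\det G>0\}$, the field
$$V=\sum_{i,j}G^{ij}(\Delta u^i-\tr\Hess u^i)\nabla u^j$$
has the required property. Gradients of test functions generate the tangent module. So countably many such sets cover almost all of $X$, and the definitions agree on overlaps.

For harmonic $u$, the same Leibniz rules give $\dv E_j=\langle V,E_j\rangle+\tr\nabla E_j$. On $\{|G-I|<1/4\}$, the frames $(E_j)$ and $(\nabla u^j)$ are dual and $\nabla\phi=0$. Differentiating $\langle E_j,\nabla u^i\rangle=\phi\,\delta_{ij}$ there, and using the symmetry of the Hessian, we get
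$$\tr\nabla E_j=\sum_i\langle\nabla_{E_i}E_j,\nabla u^i\rangle=-\sum_i\Hess u^i(E_j,E_i)=-\langle\nabla\log\sqrt{\det G},E_j\rangle.$$
The second formula follows.
\end{proof}

\begin{prop}\label{density_ray}
Let $p\in X$. On almost every ray from $p$, the function $\log\theta$ agrees almost everywhere with a locally absolutely continuous function on $(0,\ell_\alpha)$, whose derivative is $w:=\langle V,\nabla d_p\rangle$.
\end{prop}

\begin{proof}
For each center in a countable dense set and all rational $r,\delta\in(0,1)$, choose a harmonic map satisfying the inequality in (F5), if one exists. Let $\mathcal U$ be the countable family obtained by composing these maps with elements of $GL(k,\mathbb Q)$. For $u\in\mathcal U$ with domain $B$, the maximal function
$$M_u(x)=\sup\Big\{\fint_{B_s(x)}|\nabla G|:\ s\le1,\ B_{2s}(x)\subset B\Big\}$$
lies in $L^2_{\rm loc}(B)$. By (F7), almost every ray $\gamma$ has the following properties for all $u\in\mathcal U$:\\
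(i) $M_u\circ\gamma$ is locally $L^2$ where it is defined;\\
(ii) $u\circ\gamma$ and $G\circ\gamma$ are locally $W^{1,2}$, with derivatives $\langle\nabla u,\nabla d_p\rangle$ and $\langle\nabla G,\nabla d_p\rangle$;\\
(iii) for almost every $t$, the point $\gamma(t)$ lies in $\mathcal R^k$, is a Lebesgue point of $G$, and avoids the exceptional null sets of Lemmas \ref{good}(3) and \ref{drift}.\\
By (F3), every interior point of such a ray is in $\mathcal R^k$. Fix one, $x=\gamma(t_0)$. It is enough to prove the statement near $t_0$.

We first find a chart for which all points of $\gamma$ near $x$ are good. By (F5) and Lemma \ref{slow}, there are $u\in\mathcal U$ and $c'>0$ such that
\begin{equation}\label{lower}
\fint_{B_s(x)}G\ge c's^{1/4}I\quad\text{for all small }s.
\end{equation}
For $t$ near $t_0$ and $s$ small, doubling and (i) give
\begin{equation}\label{morrey}
\fint_{B_s(\gamma(t))}|\nabla G|\le\frac Cs\int_{t-s}^{t+s}M_u(\gamma(t'))\,dt'\le C's^{-1/2}.
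\end{equation}
Here $C'$ denotes constants independent of $s$ and $t$. By the Poincar\'e inequality, the averages of $G$ over $B_s(\gamma(t))$ converge uniformly to a continuous function $\bar G(t)$, and
\begin{equation}\label{holder}
\fint_{B_s(\gamma(t))}|G-\bar G(t)|\le C's^{1/2}.
\end{equation}
Comparing with \eqref{lower}, we see that $\bar G(t_0)$ is positive definite. After composing $u$ with a rational matrix, we may assume $|\bar G(t_0)-I|<\delta_1/2$. By \eqref{morrey} and \eqref{holder}, there is $r>0$ such that $\gamma(t)$ is $r$-good for all $t$ near $t_0$.

Now integrate the formula of Lemma \ref{good}(2) and let $s\to0$. The integrand is dominated by $CM_u\circ\gamma$. By Lemmas \ref{good}(3) and \ref{drift}, for almost all $t_1<t_2$ near $t_0$,
$$\Big[\log\frac\theta{\sqrt{\det G}}\Big]_{\gamma(t_1)}^{\gamma(t_2)}=\int_{t_1}^{t_2}\big\langle V-\nabla\log\sqrt{\det G},\nabla d_p\big\rangle\,dt.$$
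By (ii), the terms containing $\det G$ cancel.
\end{proof}

\subsection{Jacobian estimate along rays}

Assume in this subsection that $2\le k<N$. Write $D=D(k,N)=(k-1)(1+a)$, so that
\begin{equation}\label{def_a}
a>0,\qquad N-k=4(k-1)a(1+a).
\end{equation}
Fix $p\in X$, and let $J_\alpha$ be the continuous representative of $h_\alpha/(\theta\circ\gamma_\alpha)$. By Proposition \ref{density_ray},
\begin{equation}\label{polar}
\nu=\int(\gamma_\alpha)_\#(J_\alpha\,dt)\,d\mathfrak q(\alpha),\qquad z:=(\log J_\alpha)'=H-w.
\end{equation}

\begin{lem}\label{riccati}
On almost every ray, in the sense of distributions,
$$H'\le1-\frac{z_+^2}{k-1}-\frac{w^2}{N-k},\qquad\text{where }z_+=\max\{z,0\}.$$
\end{lem}

\begin{proof}
Fix a rational $\kappa\ge0$ and an open interval $T\Subset(0,\infty)$ with rational endpoints. Choose $\zeta\in C_c^\infty(0,\infty)$ with $\zeta'(t)=e^{\kappa t}$ on $T$. Put $f=\zeta(d_p)$ and $g=\zeta'(d_p)^2=|\nabla f|^2$. By (F7), $\Delta f$ and $\Delta g$ are finite measures with compact support. Let $Lf$ and $Lg$ be the densities of their absolutely continuous parts. On $\Omega=\{d_p\in T\}$,
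$$Lf=\zeta'\cdot(\kappa+H),\qquad Lg=2\kappa(\zeta')^2(2\kappa+H),$$
and $\Delta g$ is bounded above on $\Omega$ by a constant multiple of $\m$.

Let $P_s$ be the heat semigroup. We have $P_sf-f=\int_0^sP_\tau(\Delta f)\,d\tau$, and likewise for $g$. The Gaussian bounds and differentiation of measures show that, almost everywhere as $s\to0$,
$$\Delta P_sf\to Lf,\qquad\frac{P_sf-f}s\to Lf,\qquad\frac{P_sg-g}s\to Lg.$$
They also show that $(P_sg-g)/s$ is bounded above on compact subsets of $\Omega$, uniformly for $s\le1$. Since $\nabla P_sf\to\nabla f$ in $L^2$, Lemma \ref{drift} implies that $Q(P_sf)$ converges locally in measure to
$$Q_0=\frac{(Lf-\langle V,\nabla f\rangle)^2}k+\frac{\langle V,\nabla f\rangle^2}{N-k}.$$

We apply the usual semigroup interpolation, as in \cite{BL06}. For $0\le\varphi\in L^1\cap L^\infty$, (F6) gives
$$\frac d{d\tau}\Big(e^{2\tau}\int P_\tau\varphi\,|\nabla P_{s-\tau}f|^2\Big)\ge2\int P_\tau\varphi\;Q(P_{s-\tau}f).$$
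Therefore, almost everywhere,
\begin{equation}\label{interp}
|\nabla P_sf|^2\le e^{2s}P_sg-2sR_s,\qquad R_s:=\frac1s\int_0^sP_\tau\big(Q(P_{s-\tau}f)\big)\,d\tau\ge0.
\end{equation}
For each $i\in\mathbb N$, the function $Q_i=\min\{Q_0,i\}$ is bounded with compact support, and $\min\{Q(P_sf),Q_i\}\to Q_i$ in $L^1$. As $P_\tau$ is a strongly continuous semigroup of positive contractions on $L^1$, we get $(Q_i-R_s)_+\to0$ in $L^1$. A diagonal argument gives a sequence $s\to0$ along which $\liminf R_s\ge Q_0$ almost everywhere.

Along a ray, for $t\in T$, we have $f'=\zeta'$ and
$$(P_sf)'\le|\nabla P_sf|\le\zeta'+\frac{|\nabla P_sf|^2-g}{2\zeta'}.$$
So by \eqref{interp}, on almost every ray and for $t_1<t_2$ in $T\cap(0,\ell_\alpha)$,
$$\Big[\frac{P_sf-f}s\Big]_{\gamma(t_1)}^{\gamma(t_2)}\le\int_{t_1}^{t_2}\frac1{\zeta'}\Big(\frac{e^{2s}P_sg-g}{2s}-R_s\Big)dt.$$
The integrands are uniformly bounded above. Let $s\to0$ along our sequence. By Fatou's lemma, for almost all $t_1<t_2$,
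$$\big[\zeta'\cdot(\kappa+H)\big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\zeta'\cdot\Big(1+2\kappa^2+\kappa H-\frac{(\kappa+z)^2}k-\frac{w^2}{N-k}\Big)dt.$$
Differentiating, we obtain
$$H'\le1+\kappa^2-\frac{(\kappa+z)^2}k-\frac{w^2}{N-k}$$
almost everywhere. This holds simultaneously for all rational $\kappa\ge0$ and all $T$, hence for all real $\kappa\ge0$. At each point take $\kappa=z_+/(k-1)$. This gives the stated inequality almost everywhere. The singular part of the measure $H'$ is nonpositive by (F7), which completes the proof.
\end{proof}

\begin{prop}\label{jacobian}
On almost every ray, if $0<t_1<t_2<L\le\min\{\ell_\alpha,2\}$, then
$$J_\alpha(t_2)\le e^{C/t_1}\Big(\frac{L-t_1}{L-t_2}\Big)^{D-k+1}J_\alpha(t_1).$$
\end{prop}

\begin{proof}
Put $\tau=L-t$. Completing squares,
$$-w-\frac{\tau w^2}{N-k}\le\frac{N-k}{4\tau},\qquad-\frac{\tau z_+^2}{k-1}\le-2az+\frac{(k-1)a^2}\tau.$$
Since $(\tau H)'=-z-w+\tau H'$, Lemma \ref{riccati} and \eqref{def_a} give
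$$(\tau H)'\le\tau-(1+2a)\Big(z-\frac{(k-1)a}\tau\Big)=\tau-(1+2a)\Big(\log\big(\tau^{(k-1)a}J_\alpha\big)\Big)'.$$
Integrate from $t_1$ to $t_2$. By \eqref{H_bound}, $\tau H\le C/t_1$ at $t_1$ and $\tau H\ge-C$ at $t_2$. Finally, $(k-1)a=D-k+1$.
\end{proof}

\section{Covering estimates and Hausdorff dimension}

\subsection{Counting almost Euclidean balls}

We call $B_\rho(y)$ \emph{flat} if $\rho\le\epsilon_1$ and $e(y,\rho)<\epsilon_1$. The constant $\epsilon_1(N)>0$ is chosen in the next proof.

\begin{prop}\label{count}
Let $2\le k<N$, $0<r\le R\le1$, and $\sigma\in(0,1)$. Suppose that a ball of radius $R$ contains a flat ball with radius in $[\sigma R,R]$. Suppose that it also contains $M$ disjoint flat balls $B_i$ with radii $r_i\in[\sigma r,r]$. Then\\
(1) $M\le C(N,\sigma)\,\Theta_k(R/r)$;\\
(2) $M\le C(N,\sigma)(R/r)^{D(k,N)}$, provided that no minimal geodesic of length $2r/\sigma$ has its midpoint in one of the $B_i$.
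\end{prop}

\begin{proof}
Let $B=B_\rho(y)$ be flat, and let $u$ be given by (F5) on $B_{4\rho}(y)$. By Fubini's theorem and doubling, the quantity defining $\rho$-good points has average at most $C\delta$ over $B$. So for any $\eta>0$, if $\epsilon_1$ is small enough, Lemma \ref{good}(1) provides a set $U\subset B$ with
\begin{equation}\label{U}
\m(B\setminus U)\le\eta\,\m(B),\qquad\theta\asymp\rho^{-k}\m(B)\ \text{ on }U.
\end{equation}
These properties are scale invariant, so we may now assume $R=1$. From here on, $B_\rho(y)$ is the large flat ball, and $U$ is its subset \eqref{U}. Note that $\nu(U)\le C$. Write $B_i=B_{r_i}(y_i)$, let $U_i\subset B_i$ be the corresponding subsets, and put $B_i'=B_{r_i/2}(y_i)$ and $b=\rho/100$. By doubling we may assume $r\le\sigma^2/100$, so that $r/\sigma\le b$.

Take $y'$ with $d(y,y')=\rho/3$. Each $y_i$ has distance at least $\rho/6$ from one of $y,y'$. After discarding at most half of the $B_i$, the same point works for all $i$. Let $A$ be the ball of radius $\rho/12$ about that point. Then $A\subset B_{\rho/2}(y)$, and $7b\le d(p,x)\le2$ for $p\in A$ and $x\in B_i'$.

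Almost every pair $(p,x)\in A\times B_i'$ is joined by a unique unit speed minimal geodesic $\gamma$, starting at $p$. Call the pair \emph{admissible} if\\
(a) the set $\{t\in[b,2b]:\gamma(t)\in U\}$ has length at least $b/2$;\\
(b) $\Phi^p_{r_i/2}(x)\in U_i$.\\
For fixed $x$ and $t\in[b,2b]$, we have $\gamma(t)=\Phi^x_t(p)\in B_\rho(y)$. By \eqref{mcp} and \eqref{U}, this point misses $U$ for a proportion at most $C\eta$ of the points $p\in A$. Hence (a) fails for a proportion at most $C\eta$ of the pairs. The same holds for (b), by \eqref{mcp} with $p$ fixed. These constants depend only on $N$. We fix $\eta$, and with it $\epsilon_1$, so that at least half of the pairs are admissible.

By Fubini's theorem, there is $p\in A$ for which the sets $Z_i=\{x\in B_i':(p,x)\text{ is admissible}\}$ satisfy $\sum_i\m(Z_i)/\m(B_i')\ge M/4$. The sets $W_i=\Phi^p_{r_i/2}(Z_i)\subset U_i$ are disjoint, and $\m(W_i)\ge c\,\m(Z_i)$ by \eqref{mcp}. So by \eqref{U}, their union $W$ satisfies
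\begin{equation}\label{W_lower}
\nu(W)\ge c\,\sigma^kMr^k.
\end{equation}

We bound $\nu(W)$ from above using the rays from $p$. Let $L_\alpha=\min\{\ell_\alpha,2\}$. Almost every point of $W$ has the form $\gamma_\alpha(t)$, where $\gamma_\alpha$ satisfies (a) and $2b<t\le L_\alpha-\sigma r/2$. Averaging Proposition \ref{jacobian} over the times $t_1$ in (a) gives
$$J_\alpha(t)\le C(N,\sigma)\,(L_\alpha-t)^{k-1-D}\int_b^{2b}1_U(\gamma_\alpha(t_1))\,J_\alpha(t_1)\,dt_1.$$
Integrating in $t$ and $\alpha$, we obtain from \eqref{polar} that
$$\nu(W)\le C(N,\sigma)\,\nu(U)\int_{\sigma r/2}^2\tau^{k-1-D}\,d\tau.$$
Together with \eqref{W_lower}, this proves (1). In case (2), a ray through a point $\gamma_\alpha(t)\in W$ extends backward by $t>r/\sigma$, so $\ell_\alpha-t\le r/\sigma$. The last integral can then be restricted to $[\sigma r/2,r/\sigma]$, where it is at most $C(N,\sigma)r^{k-D}$.
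\end{proof}

\subsection{Covering the whole space}

Given $\lambda\in(0,1/4]$, we organize $X$ into trees. The \emph{vertices} of level $j\ge1$ are the points of a maximal $\lambda^j$-separated set, and for such a vertex $v$ we write $r_v=\lambda^j$. To each vertex of level $j+1$ we assign a parent of level $j$ within distance $\lambda^j$. The descendants of $v$ lie in $B_{3r_v/2}(v)$. By doubling, each vertex has at most $C(N,\lambda)$ children. The \emph{depth} of a descendant is the difference of the levels.

Call $v$ \emph{$\sigma$-thick} if $B_{r_v/2}(v)$ contains a flat ball with radius in $[\sigma r_v,r_v/2]$. Call it \emph{$\sigma$-terminal} if, in addition, no minimal geodesic of length $4r_v/\sigma$ has its midpoint in $B_{r_v}(v)$.

\begin{lem}\label{tree}
Consider spaces of rectifiable dimension $k$, where $2\le k<N$.\\
(1) At depth $j$, a $\sigma$-thick vertex has at most $C(N,\sigma)\Theta_k(\lambda^{-j})$ descendants that are $\sigma$-thick, and at most $C(N,\sigma)\lambda^{-jD(k,N)}$ that are $\sigma$-terminal.\\
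(2) Let $v_i\in X_i$ be vertices that are not $\sigma_i$-thick, where $\sigma_i\to0$. Then every limit of $(r_{v_i}^{-1}X_i,v_i)$ has rectifiable dimension less than $k$.
\end{lem}

\begin{proof}
(1) Apply Proposition \ref{count} in $B_{2r_v}(v)$, with $\sigma/2$ in place of $\sigma$.

(2) Otherwise, by (F1), the limit has rectifiable dimension $k$. Then it has a $k$-regular point $y$ within distance $1/4$ of the base point. Choose $\rho<\min\{\epsilon_1,1/8\}$ with $e(y,\rho)<\epsilon_1$. For large $i$, the corresponding ball of radius $\rho r_{v_i}$ in $X_i$ is flat, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem D]
We fix $N$ and use induction on $k$. The case $k=1$ follows from (F1), and the case $k=N$ from the Bishop-Gromov inequality. Let $2\le k<N$. The numbers $d_k=\max\{k,D(k,N)\}$ increase strictly with $k$. Fix $s\in(d_{k-1},d_k)$.

By induction we can choose $\lambda$ so small that, in any $\RCD(-1,N)$ space of rectifiable dimension less than $k$, a $\lambda$-separated subset of a closed unit ball has at most $\lambda^{-s}$ points. By Lemma \ref{tree}(2) and compactness, there is $\sigma(N)>0$ such that every vertex that is not $\sigma$-thick has at most $\lambda^{-s}$ children.

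We count the descendants of a vertex $v$ at depth $l$ according to their paths from $v$. At most $\lambda^{-sl}$ paths contain no thick vertex. Consider the paths whose first thick vertex has depth $i$ and whose last has depth $l-j$. By Lemma \ref{tree}(1), their number is at most
$$\lambda^{-si}\cdot C\,\Theta_k(\lambda^{-(l-i-j)})\cdot C\lambda^{-sj}\le C\lambda^{(d_k-s)(i+j)}\,\Theta_k(\lambda^{-l}).$$
Summing over $i,j\ge0$ shows that $v$ has at most $C\Theta_k(\lambda^{-l})$ descendants at depth $l$.

Finally, approximate the given $r$-separated set by distinct vertices at a scale comparable to $r$. By doubling, these have boundedly many ancestors at a scale comparable to $R$. The theorem follows.
\end{proof}

\subsection{Covering the singular set}

When $D(k,N)<k$, Theorem A(1) needs a further argument. It combines Lemma \ref{tree} with a dimension reduction, in the spirit of the quantitative stratification of \cite{ChNa13}.

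\begin{prop}\label{sing}
Let $1\le k\le N$, $s>D(k,N)$, $\epsilon>0$, and $r\le1$. Let $X$ be an $\RCD(-1,N)$ space of rectifiable dimension at most $k$, and let $o\in X$. Then an $r$-separated subset of $\{x\in B_1(o):e_k(x,r)\ge\epsilon\}$ has at most $C(N,s,\epsilon)r^{-s}$ points.
\end{prop}

\begin{proof}
We use induction on $k$, for all $N$ at once. If $k=1$, then by (F1) either the set lies within $C(\epsilon)r$ of the endpoints of $X$, or $X$ has diameter at most $C(\epsilon)r$. Let $k\ge2$. If the rectifiable dimension is less than $k$, the statement follows from Theorem D, because $d_{k-1}\le D(k,N)$. So assume that it equals $k$. Increasing $N$ slightly, we may assume $N>k$. Fix $s'$ with $D(k,N)<s'<s$. In this proof, constants may depend on $N,s,s',\epsilon$.

Take $\lambda=1/4$, and call a vertex $v$ \emph{bad} if $e(v,r_v)\ge\epsilon$. Give a descendant at depth $l$ the \emph{weight} $4^{-sl}$. A lower bound on $e(x,r)$ implies one on $e(v,r_v)$ for a nearby vertex of comparable scale. It therefore suffices to prove the following for all small $\epsilon$: if $r_v$ is below some positive constant, then the bad descendants of $v$ have total weight at most $C$. All vertices below are taken at such small scales.

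\emph{Step 1. At depth $l\ge1$, a vertex $v$ has at most $C_14^{(k-1)l}$ bad descendants $x$ with no bad vertex strictly between $v$ and $x$.}

We may assume that $l$ is large. We count the $x$ below one child $v'$ of $v$, which is not bad. For small $\epsilon$, we have $e(x,t)\le\epsilon_0$ for all $t\in[r_x,r_{v'}]$. Moreover, (F5) gives a map $u$ on $B_{4r_{v'}}(v')$ to which Lemma \ref{slow} applies at every such $x$. Rescale so that $r_{v'}=1$, and write $t=r_x$. Then $\fint_{B_4(v')}|\Hess u|^2\le1$.

Since $x$ is bad, Lemma \ref{rigid} and doubling give constants $R\ge1$ and $\delta>0$ with the following property: if $Rt\le1$, then every harmonic map $\tilde u:B_{Rt}(x)\to\R^k$ satisfies $\fint_{B_{Rt}(x)}|G_{\tilde u}-I|\ge\delta$. Take $\tilde u=(\fint_{B_{Rt}(x)}G_u)^{-1/2}u$, whose Gram matrix has average $I$. The Poincar\'e and Cauchy-Schwarz inequalities and Lemma \ref{slow} give
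$$\delta^2\le Ct^2\fint_{B_{Rt}(x)}|\Hess\tilde u|^2\le Ct^{7/4}\fint_{B_{Rt}(x)}|\Hess u|^2.$$
By the volume bound in Lemma \ref{slow},
$$\int_{B_{Rt}(x)}|\Hess u|^2\ge c\,t^{k-3/2}\,\m(B_4(v')).$$
The balls $B_{Rt}(x)$ have bounded overlap. So there are at most $Ct^{3/2-k}\le Ct^{1-k}$ of them.

\emph{Step 2. There is $C_2\ge1$ such that for every integer $L$ there is $\sigma>0$ with the following property. If $v$ is not $\sigma$-terminal and $r_v\le\sigma$, then $v$ has at most $C_24^{s'l}$ bad descendants at each depth $l\le L$.}

Take counterexamples with $\sigma\to0$ and $l$ fixed, and rescale by $r_v^{-1}$. In the limit we obtain an $\RCD(0,N)$ space $Z$. A ball of radius $2$ in $Z$ contains more than $C_24^{s'l}$ points that are $4^{-l}$-separated and satisfy $e_k(\cdot,4^{-l})\ge\epsilon$. By Lemma \ref{tree}(2) and the definition of terminal vertices, either $Z$ has rectifiable dimension less than $k$, or $Z$ contains a line.

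In the first case, Theorem D bounds the number of these points by $C4^{s'l}$. In the second case, $Z=\R\times Z'$, where $Z'$ is an $\RCD(0,N-1)$ space of rectifiable dimension at most $k-1$. Our points project to points of $Z'$ with $e_{k-1}(\cdot,4^{-l})\ge\epsilon'$, where $\epsilon'>0$ depends only on $\epsilon$ and $k$. The Cauchy-Schwarz inequality gives $1+\sqrt{(k-2)(N-2)}\le\sqrt{(k-1)(N-1)}$, that is,
$$1+D(k-1,N-1)\le D(k,N).$$
So the induction hypothesis applies to $Z'$ with exponent $s'-1$, and again there are at most $C4^{s'l}$ points. In both cases $C$ is independent of $l$ and $L$. Any $C_2>C$ gives a contradiction.

\emph{Step 3. Summing the weights.}

A \emph{successor} of $v$ is a bad descendant $x$ that is the first bad vertex of depth at least $L$ on the path from $v$ to $x$. Sort the successors by the depth $j<L$ of the last bad vertex before them, with $j=0$ if there is none. If $v$ is not terminal, Steps 1 and 2 bound the number of its successors at depth $l\ge L$ by
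$$\sum_{j<L}C_24^{s'j}\cdot C_14^{(k-1)(l-j)}\le C_1C_2L\,4^{s'l}.$$
We fix $L$, and then $\sigma$, so that $C_1C_2L\sum_{l\ge L}4^{(s'-s)l}\le1/2$. Then the successors of a non-terminal vertex have total weight at most $1/2$. Using doubling in place of Step 2, the successors of a terminal vertex have total weight at most some constant $C_3$.

Consider chains $v=v_0,v_1,\dots,v_i$, with $i\ge0$, in which each vertex is a successor of the previous one. A chain is determined by its endpoints, and weights multiply along it. Chains without terminal vertices have total weight at most $2$. Cut every other chain at its first and last terminal vertices. The initial pieces have total weight at most $2$. By Lemma \ref{tree}(1), the middle pieces from a given vertex have total weight at most $C\sum_l4^{(D(k,N)-s)l}\le C$. The final pieces from a given vertex have total weight at most $1+2C_3$. Hence all chains together have bounded weight. Every bad descendant of $v$ lies at depth less than $L$ below the end of some chain, so the proof is complete.
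\end{proof}

\begin{proof}[Proof of Theorem A]
(1) Let $S_{\epsilon,j}=\{x\in B_1(o):e(x,2^{-j})\ge\epsilon\}$. A point of $\mathcal S\cap B_1(o)$ lies, for some rational $\epsilon>0$, in $S_{\epsilon,j}$ for infinitely many $j$. Let $t>s>D(k,N)$. By Proposition \ref{sing}, $S_{\epsilon,j}$ is covered by $C(N,s,\epsilon)2^{sj}$ balls of radius $2^{-j}$. Since $\sum_j2^{(s-t)j}<\infty$, the set $\limsup_jS_{\epsilon,j}$ is $\mathcal H^t$-null. Thus $\mathcal H^t(\mathcal S)=0$.

(2) The lower bound follows from (F2), and the upper bound from Theorem D.
\end{proof}

We close with three remarks on sharpness.

\begin{rem}
For $k=2$, the inequality $1+\beta\le D(2,n)$ reads $n\ge4\beta^2+4\beta+2$. When $\beta\ge1/2$, this is exactly the condition produced by the curvature computation in \cite{PW22}. So in this range the Pan-Wei examples use the smallest $n$ possible for rectifiable dimension $2$. Larger $k$ is much more efficient: for every $k\ge6$ we have $D(k,k+5)>k$, so limits of $n$-manifolds with $n\ge11$ can have non-integer Hausdorff dimension greater than $n-5$.
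\end{rem}

\begin{rem}\label{rem_log}
Suppose that $D(k,n)=k$, as happens for $(k,n)=(2,10)$, $(3,9)$, and $(5,10)$. Take $d=k$ in Theorem B. The Riemannian volume of the cone $Y$ is then $t^{-1}dt\,dx$. The part of the unit ball about the origin where $t\ge2r$ has volume comparable to $\log(1/r)$ for small $r$, while each $r$-ball centered there has volume at most $Cr^k$. So the logarithm in Theorem D is needed. For $k=2$, compare the logarithmic Weyl law in \cite{DHPW23}.
\end{rem}

\begin{rem}
For Ricci limit spaces, Theorem A(2) is sharp for all $n$ and $k$, and Theorem A(1) is sharp for $k\ge2$ and $n\ge k+4$. We do not determine the best bound on $\dim_H\mathcal S$ when $k\ge2$ and $1\le n-k\le3$. There Theorem A(1) gives $\dim_H\mathcal S<k-1+\frac{n-k}4$, so the singular set is already of smaller dimension than the regular set.
\end{rem}

\end{document}
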